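\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Pad\'e approximation may fail for every choice of degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the domains in which every holomorphic function is the limit in measure of some sequence of its Pad\'e approximants. They are the plane and the discs centered at the origin, with a set of capacity zero removed. In every other domain, including the cut plane, there is a function for which no choice of degrees leads to pointwise convergence.
\end{abstract}

\section{Introduction}

The robust Pad\'e method of Gonnet, G\"uttel and Trefethen \cite{GGT} uses the SVD to decide which degrees an approximant should have, and its authors asked whether such a procedure can be made to converge pointwise. Mascarenhas \cite{MAS} showed that their rule may fail to do so. This leaves open the possibility that a better rule would succeed. A rule for choosing degrees can succeed only if the Pad\'e table contains a good sequence, so the underlying question is this: {\em in which domains is every holomorphic function the limit of some sequence of its own Pad\'e approximants?}

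The classical results concern the diagonal of the table. By the theorem of Nuttall and Pommerenke \cite{NUT,POM}, the diagonal converges in capacity when the complement of the domain is polar, that is, has logarithmic capacity zero. Rakhmanov \cite{RAK} proved that this condition is necessary for the full diagonal of every function to converge in measure. His theorem does not exclude convergence once the bad approximants are discarded, as Baker, Gammel and Wills \cite{BGW} proposed. Lubinsky \cite{LUB} and Buslaev \cite{BUS} disproved their conjecture by finding functions for which no diagonal subsequence converges locally uniformly. These results still allow one to weaken the notion of convergence, or to leave the diagonal.

In this note we answer the question for all domains, with arbitrary degrees and convergence in measure. If the domain is not the plane or a disc centered at the origin, up to a polar set, then some holomorphic function stays at a positive distance from its {\em whole} Pad\'e table. This happens in $\C\setminus[1,\infty)$, in half planes, in discs with any other center, and in the complement of any Cantor set of positive capacity. Among simply connected domains, Pad\'e approximation with the best possible degrees is thus guaranteed to work only where the Taylor series already does.

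\section{Functions which stay away from their Pad\'e table}

Let $\Omega\subset\C$ be a domain containing $0$, and let $f$ be holomorphic in $\Omega$. The $(m,n)$ Pad\'e approximant of $f$ is the rational function $r_{mn}=P/Q$ determined by
\begin{equation}\label{pade}
\deg P\le m,\qquad \deg Q\le n,\qquad Q\not\equiv0,\qquad Qf-P=O(z^{m+n+1}).
\end{equation}
We may and do assume that $P$ and $Q$ have no common zeros other than $0$.

The examples of Gammel \cite{BAKER}, Wallin \cite{WAL} and Mascarenhas are sums of blocks. Each block imitates a function with poles in $\Omega$, and misleads the approximants of certain degrees. Our function is also a sum of blocks,
\begin{equation}\label{deff}
f:=1+\sum_{j\ge j_0}f_j .
\end{equation}
We start from rational functions $\varphi_j=a_j/(\omega_jp_j)$, where $\omega_j$ has many zeros on $\partial\Omega$ and $p_j$ has far fewer zeros, placed nearby in $\Omega$. The block $f_j$ is the sum of the principal parts of $\varphi_j$ at the zeros of $\omega_j$. Seen from a distance, $f_j$ is almost equal to the simpler function $f_j-\varphi_j$, whose poles are the zeros of $p_j$. An approximant which mistakes one for the other commits the error $\varphi_j$, and we make $|\varphi_j|\ge1$ on a fixed set. The blocks are placed in turn on five pieces of the boundary. We then show that, wherever the zeros of $Q$ lie, one of the five pieces misleads the approximant.

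Here is the precise result. Convergence in capacity or in measure always refers to compact subsets of $\Omega$.

\begin{theorem}\label{main}
Let $\Omega\subset\C$ be a domain containing $0$. Let $D$ be the smallest open disc centered at $0$ which contains $\Omega$, with $D=\C$ if $\Omega$ is unbounded.
\begin{itemize}
\item[(i)] If $D\setminus\Omega$ is polar, then every function holomorphic in $\Omega$ is the limit in capacity of a sequence of its Pad\'e approximants.
\item[(ii)] If $D\setminus\Omega$ is not polar, then there are a function $f$ holomorphic in $\Omega$, a compact set $K\subset\Omega$ and $\varepsilon>0$ such that
\begin{equation}\label{far}
\area\{z\in K:\ |f(z)-r_{mn}(z)|\ge\varepsilon\}\ge\varepsilon
\end{equation}
for all $m,n\ge0$.
\item[(iii)] If $\C\setminus\Omega$ is not polar and $0<\tau\le1/2$, then there are $f$, $K$ and $\varepsilon$ as in (ii) such that \eqref{far} holds whenever $\min(m,n)\ge\tau(m+n)$.
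\end{itemize}
\end{theorem}

Convergence in capacity implies convergence in measure, and hence almost everywhere along a subsequence. Items (i) and (ii) therefore give the same characterization for these three notions. Item (iii) shows that even in a centered disc, where convergent sequences exist, they may have to leave any prescribed sector around the diagonal.

We use the following facts from potential theory, for which see \cite{RAN}. For a non-polar compact set $A$ with equilibrium measure $\mu_A$, put
\[
u_A(z):=\int\log|z-x|\,d\mu_A(x),\qquad g_A:=u_A-\log\cp A\ge0 .
\]
The set $A$ is {\em regular} if $g_A=0$ on $A$, and then $g_A$ is continuous. A polynomial $T$ of degree $M$ satisfies the Bernstein--Walsh inequality $|T|\le\|T\|_Ae^{Mg_A}$, where $\|\cdot\|_A$ is the maximum norm. The monic Fekete polynomial $\omega$ of degree $M$ for $A$ has simple zeros $y\in A$, at which
\begin{equation}\label{fekete}
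|\omega'(y)|=\|\omega(z)/(z-y)\|_A\ge(\cp A)^{M-1}.
\end{equation}
As $M\to\infty$, we have $\|\omega\|_A^{1/M}\to\cp A$, and $M^{-1}\log|\omega|\to u_A$ locally uniformly off $A$. A continuum of diameter $t$ has capacity at least $t/4$. The set function $1/\log(1/\cp A)$ is subadditive on subsets of a disc of diameter less than $1$. Relatively closed polar sets do not disconnect a domain. Finally, we need Ancona's theorem \cite{ANC}: a non-polar compact set $A$ has regular compact subsets of capacity arbitrarily close to $\cp A$.

\begin{proof}
We prove (ii) and (iii) together in six steps, and then prove (i). The main parameter is a small number $c>0$, and $\ell:=\log(1/c)$. The letter $C$ denotes constants which do not depend on $c$, $m$ or $n$. We write $\lesssim$ for an inequality up to a factor which does not depend on $m$ or $n$.

\medskip\noindent{\em Step 1: five pieces of the boundary.}
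In case (ii) the set $D\cap\partial\Omega$ is not polar. Otherwise $D\setminus\partial\Omega$ would be connected, hence equal to $\Omega$, and $D\setminus\Omega$ would be polar. In the same way, $\partial\Omega$ is not polar in case (iii). Choose a point of $\partial\Omega$, lying in $D$ in case (ii), all of whose neighborhoods meet $\partial\Omega$ in a non-polar set. After a rotation and a dilation, this point is $1$.

In case (ii), choose $0<b\le1$ and a closed disc $B\subset\Omega\cap\{|z|>e^b\}$. Let $z_B$ be its center and $B'$ the concentric closed disc of half the radius. In case (iii), put $b:=1$ and $B:=\emptyset$. Fix $0<d\le10^{-11}b$ and let
\[
\Delta:=\{|z-1|<d^2\},\qquad \mathcal A:=\{d\le|z-1|\le2d\}.
\]
In case (ii) we take $d$ so small that the harmonic measure of $\partial B'$ in $\overline\C\setminus(\overline\Delta\cup B')$ is at least $1/3$ on $\mathcal A$. This is possible because the function $\log|(z-1)/(z-z_B)|$ is harmonic in that domain, and equals $2\log d+O(1)$ on $\partial\Delta$, $O(1)$ on $\partial B'$ and $\log d+O(1)$ on $\mathcal A$. The harmonic measure on $\mathcal A$ thus tends to $1/2$ as $d\to0$.

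The equilibrium measure of $\partial\Omega\cap\{|z-1|\le d^2/4\}$ has infinite support. Choose distinct points $x_1,\dots,x_5$ in this support, and $0<\delta<d^2/12$ such that their mutual distances are at least $7\delta$.

For every small $c$ there are regular compact sets
\[
E_i\subset\partial\Omega\cap\{|z-x_i|\le\delta\},\qquad c\le\cp E_i\le2c\qquad(i=1,\dots,5).
\]
Indeed, write the non-polar set $\partial\Omega\cap\{|z-x_i|\le\delta\}$ as a finite union of compact sets of very small diameter, and add these sets one at a time. By subadditivity, some partial union has capacity between $3c/2$ and $2c$, and we apply Ancona's theorem to it.

Put $g_i:=g_{E_i}$ and $U_i:=\{g_i<1\}$. Since $g_i(z)\ge\log(|z-x_i|/\delta)$, the open set $U_i$ lies in $\{|z-x_i|<3\delta\}$. Hence the sets $U_i$ lie in $\{|z-1|<d^2/2\}$ and are at distance at least $\delta$ from each other.

\medskip\noindent{\em Step 2: five lemniscates in $\Omega$.}
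We claim that, for every large $h$, there are monic polynomials $Y_i$ of degree $h$ with
\begin{equation}\label{lemn}
(c/40)^h\le|Y_i|\le(20c)^h\ \text{ on }E_i,\qquad
K_i:=\{|Y_i|\le c^{1.01h}\}\subset\Omega\cap U_i .
\end{equation}
Choose $t>0$ such that all points at distance at most $t$ from $E_i$ lie in $U_i$. Partition $E_i$ into finitely many nonempty Borel sets $A_s$ of diameter at most $t$, and pick $y_s\in A_s$. Since $y_s\in\partial\Omega$, there is a path in $\Omega$ which starts within $t/2$ of $y_s$ and ends at $0$. Its initial part is a continuum in $\Omega\cap\{|z-y_s|\le t\}$ of diameter at least $t/2$. Let $\sigma_s$ be the equilibrium measure of this continuum. For $x\in A_s$ and $z\in\C$,
\[
-\log32\le\int\log|z-w|\,d\sigma_s(w)-\log\max(t,|z-x|)\le\log3 .
\]
The upper bound follows from $|w-x|\le2t$, and so does the lower bound when $|z-x|\ge4t$. When $|z-x|<4t$ we use that the integral is at least $\log(t/8)$.

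The integral of $\log\max(t,|z-x|)$ with respect to $d\mu_{E_i}(x)$ is the mean of $u_{E_i}$ on the circle of radius $t$ about $z$. It is at least $\log c$ for all $z$, and at most $\log(2ec)$ for $z\in E_i$. Consequently, the probability measure $\sigma:=\sum_s\mu_{E_i}(A_s)\sigma_s$ has compact support in $\Omega\cap U_i$, and its potential $\int\log|z-w|\,d\sigma(w)$ is at least $\log(c/32)$ everywhere and at most $\log(17c)$ on $E_i$.

Choose the zeros of $Y_i$ in the support of $\sigma$ so that their normalized counting measure tends weakly to $\sigma$ as $h\to\infty$. Then $h^{-1}\log|Y_i|$ tends to the potential of $\sigma$ uniformly on the complement of $\Omega\cap U_i$, which contains $E_i$. Since $c^{1.01}<c/40$ for small $c$, this proves \eqref{lemn}. We fix $h$ to be a large power of $10$.

\medskip\noindent{\em Step 3: the function $f$.}
From now on the indices of $E$, $U$, $Y$ and $K$ are read modulo $5$. Put
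\[
M_j:=10^{5j},\qquad k_j:=M_{j-4}/2 .
\]
Let $\omega_j$ be the Fekete polynomial of degree $M_j$ for $E_j$. If $j_0$ is large and $j\ge j_0$, then $h$ divides $k_j$ and
\begin{equation}\label{omega}
(c/2)^{M_j}\le|\omega_j|\le(6c)^{M_j}\quad\text{on }K_j ,
\end{equation}
because $K_j$ is a compact subset of $U_j\setminus E_j$. Define
\[
p_j:=Y_j^{k_j/h},\qquad a_j:=(6c)^{M_j}c^{1.01k_j},\qquad \varphi_j:=\frac{a_j}{\omega_jp_j}.
\]
By \eqref{lemn} and \eqref{omega},
\begin{equation}\label{big}
|p_j\varphi_j|\ge c^{1.01k_j}\quad\text{and}\quad|\varphi_j|\ge1\qquad\text{on }K_j .
\end{equation}
Let $f_j$ be the sum of the principal parts of $\varphi_j$ at the zeros of $\omega_j$. Then $\omega_jf_j$ and $p_j(f_j-\varphi_j)$ are polynomials. By \eqref{fekete} and \eqref{lemn},
\begin{equation}\label{res}
\sum_y|\Res_yf_j|\le\frac{M_ja_j}{c^{M_j-1}(c/40)^{k_j}}\le C^{M_j}c^{k_j/100}\le c^{k_j/200}
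\end{equation}
for small $c$, since $M_j/k_j$ is an absolute constant. The series \eqref{deff} therefore converges locally uniformly in $\overline\C\setminus\bigcup E_i$, and $f$ is holomorphic in $\Omega$. By increasing $j_0$ we also obtain
\begin{equation}\label{near1}
|f-1|\le1/2\quad\text{outside }\textstyle\bigcup_i\{g_i<1/2\}.
\end{equation}

We take $K:=B\cup K_1\cup\dots\cup K_5$, and write
\[
r:=r_{mn},\qquad\lambda:=m+n,\qquad N:=\min(m,n).
\]
It suffices to prove \eqref{far} for large $\lambda$. Indeed, it then follows that $f$ is not rational, so each of the finitely many remaining approximants differs from $f$, and we decrease $\varepsilon$. In case (ii) we may also assume that
\begin{equation}\label{onB}
|f-r|\le1/4\ \text{ on $B$, outside a set of area at most }\area(B)/8,
\end{equation}
since otherwise there is nothing to prove. In case (iii) we have $N\ge\tau\lambda$ instead.

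\medskip\noindent{\em Step 4: $r$ is very close to $f$ on a circle.}
We show that, for large $\lambda$, there is a circle $\Gamma\subset\mathcal A$ with center $1$ such that
\begin{equation}\label{circle}
|f-r|\le e^{-b\lambda/8}\quad\text{on }\Gamma .
\end{equation}
Suppose first that $n\le m$. Normalize $Q$ to be a product of factors $z-y$ with $|y|\le2$ and $1-z/y$ with $|y|>2$. Then $|Q|\le C^N$ on $\Delta\cup B$. We have $|z-y|\ge\bigl||z-1|-|y-1|\bigr|$, and a monic polynomial of degree $k$ has norm at least $(d/4)^k$ on $[d,2d]$. So we can choose $\Gamma$ with $|Q|\ge C^{-N}$ on $\Gamma$.

Let $T$ be the product of the Fekete polynomials of degree $\lfloor N/5\rfloor$ for $E_1,\dots,E_5$. Then $|T|\lesssim(6c)^{N/5}$ on $U:=\bigcup U_i$, while $|T|\le C^N$ on $B$ and $|T|\ge C^{-N}$ on $\Gamma$. By \eqref{pade}, the function
\[
\Psi:=T\,(Qf-P)/z^{\lambda+1}
\]
is holomorphic outside $Z:=\bigcup\{g_i\le1/2\}$ and vanishes at $\infty$. Fix a cycle $\Sigma$ in $U\setminus Z$ which winds once around the points of $Z$ and not around the points outside $U$. For $z\notin\Delta$, Cauchy's formula gives
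\[
\Psi(z)=\frac1{2\pi\ii}\int_\Sigma\frac{(TQf)(w)}{w^{\lambda+1}(z-w)}\,dw ,
\]
because the term containing $P$ is holomorphic in $U$. Thus $|\Psi|\le H$ outside $\Delta$, for a positive number $H\lesssim C^Nc^{N/5}e^{d\lambda}$.

In case (iii) it follows that $|f-r|\lesssim C^Nc^{N/5}e^{3d\lambda}\le e^{-b\lambda/7}$ on $\Gamma$, if $c$ is small in terms of $\tau$.

In case (ii) we have $|\Psi|\le H':=2C^Ne^{-b\lambda}$ on $B$, outside the exceptional set in \eqref{onB}. Put $X:=\max(0,\log(H/H'))$. The function $v:=\log(|\Psi|/H)$ is subharmonic and nonpositive outside $\Delta$. The mean value inequality, on discs of the same radius as $B'$, gives $v\le-X/2$ on $B'$. By the choice of $d$, we get $v\le-X/6$ on $\mathcal A$. Hence $|\Psi|\le H^{5/6}H'^{1/6}$ on $\Gamma$, and there
\[
|f-r|\lesssim C^Nc^{N/6}e^{(3d-b/6)\lambda}\le e^{-b\lambda/7}
\]
for small $c$. This proves \eqref{circle} when $n\le m$.

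When $m<n$ we apply the same argument to the relation $P\cdot(1/f)-Q=O(z^{\lambda+1})$. By \eqref{near1}, the function $1/f$ is holomorphic and bounded by $2$ outside $Z$, and $|1/f-1/r|\le2$ at the points of $B$ where $|f-r|\le1/4$. We obtain $|1/f-1/r|\lesssim e^{-b\lambda/7}$ on a circle $\Gamma$, which again implies \eqref{circle}.

\medskip\noindent{\em Step 5: $r$ has many poles inside $\Gamma$.}
Let $Q_0$ be the monic factor of $Q$ formed by its zeros inside $\Gamma$, and let $\nu:=\deg Q_0$. These zeros are the poles of $r$ inside $\Gamma$. Since $|r-1|<1$ on $\Gamma$, the argument principle shows that $r$ also has $\nu$ zeros there. Thus $\nu\le N$. We claim that, for large $\lambda$,
\begin{equation}\label{many}
\lambda\le10^7\,\ell\nu/b .
\end{equation}
Let $j\ge j_0$ be the least index with $M_j\ge3\nu$, and put
\[
T:=(z-1)^s\,Q_0\prod_{i=j_0}^{j-1}\omega_i\prod_{i=j}^{j+4}p_i ,
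\]
with $s\ge0$ chosen so that $\deg T=M_j+k_j-1$. This is possible because
\[
\nu+\sum_{i=j_0}^{j-1}M_i+k_{j+1}+\dots+k_{j+4}\le0.9M_j .
\]
Note that $|T|\le1$ on and inside $\Gamma$. Write $I(u):=(2\pi\ii)^{-1}\int_\Gamma Tu\,dz$. Then $I(r)=I(1)=0$, and $I(f_i)=0$ for $i<j$. For $j\le i\le j+4$ we have $I(f_i)=I(\varphi_i)$. Expanding at infinity, we see that this equals $a_j$ for $i=j$ and $0$ for the other four indices. By \eqref{res}, the terms with $i\ge j+5$ contribute at most $2c^{250M_j}$ in total. Since $a_j\ge c^{2M_j}$, we conclude from \eqref{circle} that
\[
\tfrac12c^{2M_j}\le|I(f)|=|I(f-r)|\le\tfrac12e^{-b\lambda/8}.
\]
Thus $b\lambda\le16\ell M_j$. For large $\lambda$ this forces $j>j_0$, so $M_j<3\cdot10^5\nu$, and \eqref{many} follows.

In particular, $\nu\to\infty$ with $\lambda$. Now write
\[
W:=Q/z^{\lambda+1}=Q_0V .
\]
All zeros of $Q/Q_0$ are at distance at least $d$ from $1$, so $\bigl|\log|V(z)/V(1)|\bigr|\le2d\lambda$ on $\overline\Delta$. By \eqref{many} and the choice of $d$, we have $d\lambda\le10^{-4}\ell\nu$. Multiplying $P$ and $Q$ by a constant, we may therefore assume that
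\begin{equation}\label{flat}
c^{0.001\nu}\le|V|\le1\quad\text{on }\overline\Delta .
\end{equation}

\medskip\noindent{\em Step 6: one of the blocks misleads $r$.}
Define $J$ by $M_J\le\nu/100<M_{J+1}$. For large $\lambda$ we have $J\ge j_0$. The blocks $f_{J+1},\dots,f_{J+5}$ have their poles on five different sets $E_i$. Put $s_i:=\|Q_0\|_{E_i}\le1$, and now let $j$ be an index in $\{J+2,J+3,J+4\}$ for which $s_j$ is largest. Then
\begin{equation}\label{sizes}
M_j>1000\nu,\qquad k_j\le0.005\nu,\qquad\sum_{i=j_0}^JM_i\le0.011\nu,\qquad k_{J+6}>500\nu .
\end{equation}

The polynomial $Q_0$ cannot be very small on all three sets $E_{J+2}$, $E_{J+3}$, $E_{J+4}$. Indeed,
\[
\log s_i\ge\int\log|Q_0|\,d\mu_{E_i}=\sum_{Q_0(y)=0}u_{E_i}(y).
\]
We always have $u_{E_i}(y)\ge\log c$, and each $y$ is at distance at least $\delta/2$ from two of the three sets. Adding the three inequalities, we obtain
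\begin{equation}\label{third}
s_j\ge(c\,\delta^2/4)^{\nu/3}.
\end{equation}

We use this to build a test polynomial which isolates the block $f_j$. Let $\mathcal I:=\{J+1,\dots,J+5\}\setminus\{j\}$. For $i\in\mathcal I$, let $\psi_i$ be the Fekete polynomial for $E_i$ of degree $\lceil0.4\nu\rceil$ if $i\in\{J+1,J+5\}$, and of degree $\lceil0.07\nu\rceil$ otherwise. Put
\[
T:=p_j\prod_{i=j_0}^J\omega_i\prod_{i\in\mathcal I}\psi_i .
\]
By \eqref{sizes}, $\deg T\le0.956\nu+4\le\nu\le N$. Hence $TW(f-r)=T(Qf-P)/z^{\lambda+1}$ is holomorphic outside $\bigcup E_i$ and vanishes at $\infty$. For $z\in K_j$ define
\[
\mathcal Lu(z):=\frac1{2\pi\ii}\int_{\partial\Delta}\frac{(TWu)(w)}{w-z}\,dw .
\]
Then $\mathcal L(f-r)=0$. We have $\mathcal Lu=TWu$ whenever $TWu$ is holomorphic on $\overline\Delta$. This is so for $u=r$, for $u=1$, for $u=f_i$ with $i\le J$, and for $u=f_j-\varphi_j$. For $i\in\mathcal I$ we compute $\mathcal Lf_i$ by residues. With $S:=1+\sum_{i=j_0}^{J+5}f_i$, the equation $\mathcal Lr=\mathcal Lf$ becomes
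\begin{equation}\label{key}
TW\,(r-S+\varphi_j)=\mathcal E\quad\text{on }K_j,
\end{equation}
where
\[
\mathcal E(z):=\sum_{i\in\mathcal I}\ \sum_{y}\frac{(TW)(y)\Res_yf_i}{y-z}+\mathcal L\varphi_j(z)+\sum_{i\ge J+6}\mathcal Lf_i(z).
\]

Let us bound $\mathcal E$. Every monic linear factor of $TQ_0$ has modulus at most $1$ on $\overline\Delta$, and $\|\psi_i\|_{E_i}\le(6c)^{\deg\psi_i}$ for large $\nu$. By \eqref{res}, \eqref{flat} and the choice of $j$, the double sum is at most
\[
\delta^{-1}\sum_{i\in\mathcal I}s_i\|\psi_i\|_{E_i}\le C^\nu\bigl(c^{0.4\nu}+s_jc^{0.07\nu}\bigr).
\]
On $\partial\Delta$ we have, by \eqref{res} and \eqref{sizes}, for small $c$,
\[
|\varphi_j|\le\Bigl(\frac{12c}{d^2}\Bigr)^{M_j}\Bigl(\frac{2c^{1.01}}{d^2}\Bigr)^{k_j}\le c^\nu,
\qquad\sum_{i\ge J+6}|f_i|\le\frac4{d^2}\,c^{2.5\nu}\le c^\nu .
\]
Moreover, $|\mathcal Lu|\le2\|u\|_{\partial\Delta}$ on $K_j$. Since $0.4=1/3+1/15$ and $0.07>1/15$, inequality \eqref{third} yields
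\begin{equation}\label{noise}
|\mathcal E|\le C^\nu s_j\,c^{\nu/15}\quad\text{on }K_j .
\end{equation}

Next we find a subset of $K_j$ on which $|TW\varphi_j|$ is much larger than this. Let $K_j':=\{|Y_j|\le(c^{1.01}/2)^h\}$. Then $g_{K_j'}=\log^+(2|Y_j|^{1/h}c^{-1.01})$, which by \eqref{lemn} is at most $\log(40c^{-0.01})$ on $E_j$. The Bernstein--Walsh inequality and \eqref{third} give a point $z_0\in K_j'$ with
\[
|Q_0(z_0)|\ge s_j\,(c^{0.01}/40)^\nu\ge c^\nu .
\]
There is $\varrho>0$, independent of $m$ and $n$, such that the disc of radius $\varrho$ about $z_0$ lies in $K_j$. On this disc $-\log|Q_0|$ is nonnegative, and its mean is at most $X_0:=-\log|Q_0(z_0)|\le\ell\nu$. By Markov's inequality, it exceeds $X_0+\nu$ on at most a fraction $\ell/(\ell+1)$ of the disc. Hence there is a set $G\subset K_j$ with
\[
\area(G)\ge\frac{\pi\varrho^2}{\ell+1},\qquad|Q_0|\ge C^{-\nu}s_j\,c^{0.01\nu}\ \text{ on }G .
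\]
On $K_j$, inequalities \eqref{omega}, \eqref{big} and \eqref{sizes} and the separation of the sets $U_i$ give
\[
|p_j\varphi_j|\ge c^{0.006\nu},\qquad\prod_{i=j_0}^J|\omega_i|\ge(c/2)^{0.011\nu},\qquad\prod_{i\in\mathcal I}|\psi_i|\ge\delta^\nu .
\]
Together with \eqref{flat}, this shows that
\[
|TW\varphi_j|\ge C^{-\nu}s_j\,c^{0.028\nu}\quad\text{on }G .
\]
Comparing with \eqref{noise}, we get $|\mathcal E|\le C^\nu c^{0.03\nu}|TW\varphi_j|\le\frac12|TW\varphi_j|$ on $G$ for small $c$. This is the last of finitely many conditions on $c$, none of which involves $m$ or $n$.

Now \eqref{key} and \eqref{big} give $|r-S|\ge|\varphi_j|/2\ge1/2$ on $G$, apart from finitely many points. Since $J\to\infty$ with $\lambda$, we have $|f-S|\le1/4$ on $K$ for large $\lambda$. Thus $|f-r|\ge1/4$ on a subset of $K$ of area at least $\pi\varrho^2/(\ell+1)$, and items (ii) and (iii) are proved.

\medskip\noindent{\em Proof of (i).}
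Let $f$ be any function holomorphic in $\Omega$, let $K\subset\Omega$ be compact and let $0<\alpha<1$. It suffices to find $m$ and $n$ such that $|f-r_{mn}|\le\alpha$ on $K$ outside a set of capacity at most $\alpha$.

The moduli of the points of a polar set form a set of length zero. So we can choose $R_1<R$ such that $K\subset\{|z|\le R_1\}$ and the circle $|z|=R$ lies in $\Omega$. The set $A:=\{|z|\le R\}\setminus\Omega$ is compact and polar, and lies in $\{|z|>R_0\}$ for some $R_0>0$. Given $0<\eta<1$, there is a monic polynomial $Y$, of some degree $h$ and with zeros in $A$, such that $|Y|<\eta^h$ on $A$. Let
\[
O:=\{|Y|<\eta^h,\ R_0<|z|<R\}\setminus K .
\]
Take a cycle $\Sigma$ in $O\setminus A$ which winds once around the points of $A$ and not around the points outside $O$, and put $T:=Y^{\lfloor n/h\rfloor}$. If $A$ is empty, take $T:=1$ and omit $\Sigma$. For $z\in K$ and $\lambda=m+n$, Cauchy's formula gives
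\[
\frac{T(z)(Qf-P)(z)}{z^{\lambda+1}}=\frac1{2\pi\ii}\Bigl(\int_{|w|=R}-\int_\Sigma\Bigr)\frac{(TQf)(w)}{w^{\lambda+1}(w-z)}\,dw .
\]
The term containing $P$ contributes nothing, because it is holomorphic in $O$ and $\deg(TP)\le\lambda$.

Normalize $Q$ to be a product of factors $z-y$ with $|y|\le2R$ and $1-z/y$ with $|y|>2R$. Then $|TQ|\ge(\alpha/2)^{2n}$ on $K$ outside a lemniscate of capacity at most $\alpha$, and there
\[
|f-r_{mn}|\lesssim(C/\alpha)^{2n}\Bigl((R_1/R)^\lambda+\eta^n(R/R_0)^\lambda\Bigr),
\]
with $C$ independent of $\eta$. Take $n=\lfloor\theta m\rfloor$, with $\theta>0$ so small that the first term tends to $0$ as $m\to\infty$. Then take $\eta$ so small that the second term does too. This completes the proof.
\end{proof}

\section{Acknowledgments and related work}

The question treated here comes from \cite{GGT} and \cite{MAS}; see \cite{BM} for more on spurious poles of robust approximants. The idea of blocks which imitate poles is due to Gammel and Wallin. The use of an auxiliary polynomial in the error formula is the method of Nuttall and Pommerenke. Item (i) is a routine application of that method, included to complete the characterization, and we claim no novelty for it. Non-diagonal sequences are studied from this point of view in \cite{LUBND}.

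The closest earlier result is Rakhmanov's theorem \cite{RAK} on the full diagonal sequence. Item (ii) is the corresponding statement for all sequences in the table at once. With $\tau=1/2$, item (iii) extends Rakhmanov's theorem to all diagonal subsequences. In the unit disc this also rules out the version of the Baker--Gammel--Wills conjecture with convergence in capacity throughout the disc, discussed in \cite{STAHL} and \cite[Section 8]{LUB}.

Theorem \ref{main} has two limits. The sets $K_i$ lie close to $\partial\Omega$, so it does not exclude convergence in smaller regions. Also, when $D\setminus\Omega$ is polar and nonempty, it does not decide whether some sequence in the table converges locally uniformly.

\begin{thebibliography}{99}

\bibitem{ANC} A. Ancona, {\em D\'emonstration d'une conjecture sur la capacit\'e et l'effilement}, C. R. Acad. Sci. Paris S\'er. I Math., 297 (1983), pp.~393--395.

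\bibitem{BGW} G. A. Baker Jr., J. L. Gammel and J. G. Wills, {\em An investigation of the applicability of the Pad\'e approximant method}, J. Math. Anal. Appl., 2 (1961), pp.~405--418.

\bibitem{BAKER} G. A. Baker Jr. and P. Graves-Morris, {\em Pad\'e Approximants, Part I: Basic Theory}, Addison-Wesley, 1981.

\bibitem{BM} B. Beckermann and A. C. Matos, {\em Algebraic properties of robust Pad\'e approximants}, J. Approx. Theory, 190 (2015), pp.~91--115.

\bibitem{BUS} V. I. Buslaev, {\em On the Baker--Gammel--Wills conjecture in the theory of Pad\'e approximants}, Sb. Math., 193 (2002), pp.~811--823.

\bibitem{GGT} P. Gonnet, S. G\"uttel and L. N. Trefethen, {\em Robust Pad\'e approximation via SVD}, SIAM Review, 55 (2013), pp.~101--117.

\bibitem{LUBND} D. S. Lubinsky, {\em On non-diagonal Pad\'e approximants}, J. Math. Anal. Appl., 78 (1980), pp.~405--428.

\bibitem{LUB} D. S. Lubinsky, {\em Rogers--Ramanujan and the Baker--Gammel--Wills (Pad\'e) conjecture}, Ann. of Math., 157 (2003), pp.~847--889.

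\bibitem{MAS} W. F. Mascarenhas, {\em Robust Pad\'e approximants may have spurious poles}, J. Approx. Theory, 189 (2015), pp.~76--80.

\bibitem{NUT} J. Nuttall, {\em The convergence of Pad\'e approximants of meromorphic functions}, J. Math. Anal. Appl., 31 (1970), pp.~147--153.

\bibitem{POM} Ch. Pommerenke, {\em Pad\'e approximants and convergence in capacity}, J. Math. Anal. Appl., 41 (1973), pp.~775--780.

\bibitem{RAK} E. A. Rakhmanov, {\em On the convergence of Pad\'e approximants in classes of holomorphic functions}, Math. USSR-Sb., 40 (1981), pp.~149--155.

\bibitem{RAN} T. Ransford, {\em Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{STAHL} H. Stahl, {\em Conjectures around the Baker--Gammel--Wills conjecture}, Constr. Approx., 13 (1997), pp.~287--292.

\bibitem{WAL} H. Wallin, {\em The convergence of Pad\'e approximants and the size of the power series coefficients}, Appl. Anal., 4 (1974), pp.~235--251.

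\end{thebibliography}
\end{document}
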